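\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\sVect}{\mathrm{sVect}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ot}{\otimes}
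\newcommand{\op}{\oplus}
\DeclareMathOperator{\chr}{char}

\title{A four-dimensional TQFT categorifying the Casson invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine the fields over which the Casson invariant $\lambda$ is categorified, with Floer's normalization, by a four-dimensional TQFT in the sense of Atiyah. There is a symmetric monoidal functor from the whole almost complex cobordism category to $\Z/2$-graded vector spaces, with Euler characteristic $\pm2\lambda(Y)$ on every homology sphere $Y$, if and only if the field has characteristic two.

The theory in characteristic two is built from Heegaard Floer homology. Its state spaces contain the reduced Floer homology of every homology sphere.

The obstruction in other characteristics holds for every tangential structure. It also shows that the factor two cannot be removed over any field.
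\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Atiyah's formulation \cite{Ati88}, a four-dimensional topological quantum field theory (TQFT) attaches a vector space to each closed $3$-manifold and a linear map to each cobordism. Gluing becomes composition, and disjoint union becomes tensor product. The motivating example in this dimension is the instanton homology $I_*(Y)$ of Floer \cite{Flo88}. By a theorem of Taubes \cite{Tau90}, its Euler characteristic is twice the Casson invariant $\lambda(Y)$, up to a sign convention.

All manifolds below are smooth, compact, and oriented. A \emph{homology sphere} is an integral homology $3$-sphere, and $\F$ denotes the field with two elements.

Floer theory does not itself satisfy Atiyah's axioms; see \cite{Don02}. Floer's functor is defined only on homology spheres. The instanton functor of Kronheimer--Mrowka \cite{KM11} and its chain-level lift by Ye \cite{Ye26} allow disconnected manifolds, but require non-integral bundles, which homology spheres do not carry. The graph TQFT of Zemke \cite{Zem15} allows all manifolds, but it requires an embedded graph, and its finite-dimensional version has Euler characteristic $1$ on every homology sphere. Moreover, the identity of any nonempty $Y$ factors through $Y\sqcup S^3$, whereas $I_*(S^3)=0$. So the Floer groups must be enlarged to obtain a TQFT. The problem is whether this can be done without losing the Casson invariant as the Euler characteristic.

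To state the problem precisely, let $\theta:B\to BSO(4)$ be a tangential structure with $B$ nonempty. Let $\Cob^\theta$ be the following category.
\begin{itemize}
\item An object $(Y,\xi)$ is a closed $3$-manifold, possibly empty or disconnected, with a $\theta$-structure $\xi$ on $\R\op TY$.
\item A morphism is a cobordism with a $\theta$-structure, up to diffeomorphism and homotopy of the structure, both relative to the boundary. No condition is imposed on its components.
\end{itemize}
We write $\Cob$ for the oriented category and $\Cob^J$ for the almost complex one. A \emph{TQFT over a field $\K$} is a symmetric monoidal functor
\[
Z:\Cob^\theta\longrightarrow\sVect_\K
\]
to finite-dimensional $\Z/2$-graded vector spaces and even maps, with the Koszul sign rule. For $a\in\Z$, we say that $Z$ \emph{categorifies $a\lambda$} if
\[
\chi(Z(Y,\xi))=\pm a\lambda(Y)\in\Z
\]
for every homology sphere $Y$ and every $\xi$. The sign must be allowed to depend on $(Y,\xi)$, because dual objects have the same Euler characteristic and $\lambda(-Y)=-\lambda(Y)$. For the same reason some tangential structure is needed. Almost complex structures are the ones used to grade instanton homology in \cite{KM11,Ye26}.

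Our main result solves the problem over every field.

\begin{theorem}[{\S\ref{subsec: proof of existence} and Theorem \ref{thm: obstruction}}]\label{thm: main}
Let $\K$ be a field. There is a TQFT $\Cob^J\to\sVect_\K$ that categorifies $2\lambda$ if and only if $\chr\K=2$.

If $a\neq0$ in $\K$, then no TQFT over $\K$ categorifies $a\lambda$, for any tangential structure. In particular, $\lambda$ itself is not categorified over any field.
\end{theorem}

\begin{remark}
The theory that we construct vanishes on closed connected $4$-manifolds. Its content lies in the state spaces and in the maps of cobordisms with boundary, which include Heegaard Floer cobordism maps; see Theorem \ref{thm: oriented}. We do not identify its state spaces with instanton homology.
\end{remark}

\begin{remark}
The obstruction also applies to chain-level theories with values in perfect $2$-periodic complexes over $\Z$. Indeed, rational homology is a symmetric monoidal functor on such complexes and preserves Euler characteristics.
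\end{remark}

We now describe the construction. We truncate $HF^-(Y)$ so that it becomes finite-dimensional, and we keep only the maps of $\F$-homology cobordisms. We then extend this functor to all connected $3$-manifolds by a variant of the universal construction of Blanchet--Habegger--Masbaum--Vogel \cite{BHMV95}. The extension is finite-dimensional because the effect of a piece of a cobordism is recorded by a Floer cycle of bounded degree, together with finitely many homological data. This step uses the gluing law at the chain level.

Adding duals gives a theory that satisfies the gluing axiom along one boundary component at a time, as long as no loop of components is created. The part coming from Floer homology has Euler characteristic $\lambda$, and we arrange that the rest has Euler characteristic zero. Finally, we tensor with the Frobenius algebra $\F[x]/(x^2)$. Its handle element is $2x=0$, and this supplies the missing gluing axiom. The last step accounts for both the characteristic and the factor two. Related devices for suppressing loops appear in the half-projective TQFTs of Kerler \cite{Ker98} and in the work of Pandharipande--Zvonkine \cite{PZ19}.

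\section{Sketch of further results}
In this section, we give more precise forms of the two halves of Theorem \ref{thm: main} and discuss related work.

\subsection{Oriented cobordisms and Floer homology}
The theory is first built on oriented cobordisms, where the maps are homogeneous but may be odd. The degree $\iota(W)\in\Z/2$ is given in Definition \ref{defn: degree}, and $[1]$ denotes the parity shift.

\begin{theorem}[{\S\ref{subsec: proof of existence}}]\label{thm: oriented}
There is a symmetric monoidal functor $Z$ from $\Cob$ to finite-dimensional $\F$-vector spaces, with multiplicative $\Z/2$-gradings on the spaces $Z(Y)$, that has the following properties.
\begin{enumerate}[leftmargin=*]
\item Every map $Z(W)$ is homogeneous of degree $\iota(W)$.
\item For a homology sphere $Y$, there is a graded decomposition
\[
Z(Y)\cong\bigl(HF^-_{\geq-1}(Y)[1]\op HF^+_{\leq-1}(Y)\bigr)^{\op2}\op E(Y),\qquad \chi(E(Y))=0.
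\]
The space in parentheses is isomorphic to $HF^+_\red(Y)\op\F^{|d(Y)|/2}$, and
\[
\chi(Z(Y))=2\lambda(Y).
\]
\item An $\F$-homology cobordism between homology spheres preserves this decomposition. On each copy of $HF^-_{\geq-1}$, it acts by the sum of its Heegaard Floer maps over all spin$^c$ structures.
\end{enumerate}
\end{theorem}

\subsection{The obstruction}
The Euler characteristics of a four-dimensional TQFT are the values of a three-dimensional one. Hence they are matrix coefficients of representations of mapping class groups, or of extensions of their finite index subgroups. We show that the Casson invariant modulo a prime is never such a coefficient. The inputs are Morita's formula for $\lambda$ \cite{Mor89} and Deligne's theorem on the universal central extension of $\Sp(2g,\Z)$ \cite{Del78}.

The use of Deligne's theorem against field theories is due to Gripaios--Randal-Williams \cite{GRW26}, who show that TQFTs do not detect the Milnor sphere; see also Krannich--Randal-Williams \cite{KRW20}. For surfaces, the relevant central extension goes back to Hain \cite{Hai93}. Nowak \cite{Now26} combines it with Deligne's theorem to show that certain quotients of mapping class groups are not residually finite. Lemma \ref{lem: Casson mod p} is in the same spirit, but we need it at every prime, including $2$. Relations between the Casson invariant and three-dimensional TQFTs modulo $p$ were studied by Kerler \cite{Ker02}.

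\subsection{Further direction: odd characteristic}
Theorem \ref{thm: main} leaves open whether $p\lambda$ is categorified in odd characteristic $p$. The algebra $\F_p[x]/(x^p)$ again has zero handle element. However, our method would need a version of the graph TQFT with signs, and we do not pursue this.

\subsection{Organization of the later sections}
In \S\ref{sec: cobordism}, we fix the gradings and define tree algebras. In \S\ref{sec: Floer}, we recall the facts about Heegaard Floer homology that we need. In \S\ref{sec: algebra}, we build a tree algebra from Floer homology, and in \S\ref{sec: functor} we turn it into a TQFT. In \S\ref{sec: obstruction}, we prove the obstruction, using a lemma on mapping class groups from Appendix \S\ref{sec: appendix}.

\section{Preliminaries on cobordism categories}\label{sec: cobordism}
In this section, we reduce the almost complex problem to an oriented one and introduce the intermediate structure used in the construction.

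\subsection{Degrees}
\begin{definition}\label{defn: degree}
For a closed $3$-manifold $Y$, set $\beta(Y)=b_1(Y)-b_0(Y)$. The \emph{degree} of a cobordism $W:Y_0\to Y_1$ is
\[
\iota(W)=\frac{\chi(W)+\sigma(W)+\beta(Y_1)-\beta(Y_0)}{2}\pmod2.
\]
\end{definition}

The numerator is even, by the exact sequence of $(W,\partial W)$ and Poincar\'e duality. The degree is additive under disjoint union and, by Novikov additivity, under composition. It vanishes on cylinders. If an incoming component $Y$ is regarded instead as an outgoing component $-Y$, then the degree changes by $\beta(Y)$.

\begin{definition}\label{defn: graded TQFT}
A \emph{graded oriented TQFT} is a symmetric monoidal functor $Z$ from $\Cob$ to finite-dimensional $\F$-vector spaces, together with $\Z/2$-gradings on the spaces $Z(Y)$, such that the monoidal isomorphisms are even and $Z(W)$ has degree $\iota(W)$.
\end{definition}

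The next shift is the one that compares the standard grading of instanton homology with the grading by almost complex structures in \cite[\S6.1]{Ye26}.

\begin{proposition}\label{prop: regrade}
A graded oriented TQFT $Z$ determines a TQFT $Z^J:\Cob^J\to\sVect_\F$ such that $Z^J(Y,J)$ is either $Z(Y)$ or $Z(Y)[1]$.
\end{proposition}
\begin{proof}
By \cite[Lemma 4.4]{Gom98}, there are almost complex cobordisms $X:\varnothing\to(Y,J)$ and $X':(Y,J)\to\varnothing$. A closed almost complex $4$-manifold satisfies $\chi+\sigma\equiv0\pmod4$, so $\iota(X)=\iota(X')$. Thus $e(Y,J)=\iota(X)$ does not depend on $X$. It is additive under disjoint union, and an almost complex cobordism $W:(Y_0,J_0)\to(Y_1,J_1)$ has degree $e(Y_1,J_1)-e(Y_0,J_0)$. Set
\[
Z^J(Y,J)=Z(Y)[e(Y,J)],\qquad Z^J(W)=Z(W).
\]
These maps are even. There are no signs in characteristic two, so $Z^J$ is symmetric monoidal.
\end{proof}

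\subsection{Tree algebras}
\begin{definition}\label{defn: tree algebra}
A \emph{tree algebra} $A$ assigns a finite-dimensional $\Z/2$-graded $\F$-vector space $A(Y)$ to each closed connected $3$-manifold $Y$. To each connected cobordism $W:Y_1\sqcup\cdots\sqcup Y_n\to Y$, with $n\geq0$ and all $Y_i$ and $Y$ connected, it assigns a map
\[
A(W):A(Y_1)\ot\cdots\ot A(Y_n)\longrightarrow A(Y)
\]
of degree $\iota(W)$. We require the following.
\begin{enumerate}[leftmargin=*]
\item $A(W)$ depends only on the morphism represented by $W$, and it is compatible with reordering the inputs. Identity cylinders give identity maps.
\item Gluing the output of $W'$ to one input of $W$ corresponds to composing $A(W')$ with $A(W)$ in that variable.
\item\label{item: loops} $A(W)=0$ if the interior of $W$ contains a closed connected two-sided hypersurface that does not separate $W$.
\end{enumerate}
\end{definition}

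\section{Preliminaries on Heegaard Floer homology}\label{sec: Floer}
In this section, we construct the functor on homology spheres that will be extended. All homology groups have coefficients in $\F$ unless stated otherwise.

\subsection{Cobordism maps}
Fix a basepoint on each closed connected $3$-manifold. Call a spin$^c$ structure \emph{torsion} if its first Chern class is torsion. A compact manifold has finitely many of these. Let $HF^-_\tor(Y)$ be the sum of the groups $HF^-(Y,\mathfrak t)$ over torsion $\mathfrak t$. It is a finitely generated $\Q$-graded $\F[U]$-module with $\deg U=-2$. Hence
\begin{equation}\label{eq: finite}
\dim HF^-_{\tor,\geq c}(Y)<\infty\quad\text{for every }c\in\Q.
\end{equation}
Our convention is that the generator $1\in HF^-(S^3)$ has degree $-2$.

We use the following results of Ozsv\'ath--Szab\'o \cite{OS06} and Zemke \cite{Zem15,Zem21}. A map associated with a spin$^c$ structure is understood to vanish on the summands belonging to other spin$^c$ structures on the incoming end.

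\begin{theorem}[\cite{OS06,Zem15,Zem21}]\label{thm: HF}
Let all $3$-manifolds below be closed and connected, and all cobordisms connected.
\begin{enumerate}[leftmargin=*]
\item\label{item: maps} A cobordism $W:Y_0\to Y_1$ with a spin$^c$ structure $\fs$ induces a map
\[
f_{W,\fs}:HF^-(Y_0)\to HF^-(Y_1),
\]
independent of the path joining the basepoints. Cylinders induce the identity. If $\fs$ is torsion, then $f_{W,\fs}$ has degree $-(2\chi(W)+3\sigma(W))/4$.
\item\label{item: composition} For $P:Y_0\to Y$ and $Q:Y\to Y_1$, we have
\[
f_{Q,\fs_Q}\circ f_{P,\fs_P}=\sum_\fs f_{Q\circ P,\fs},
\]
where $\fs$ ranges over the spin$^c$ structures that restrict to $\fs_P$ and $\fs_Q$.
\item\label{item: three ends} A cobordism $Q:Y_0\sqcup Y\to Y_1$ with a spin$^c$ structure $\fs_Q$ admits a chain map
\[
g_{Q,\fs_Q}:CF^-(Y_0)\ot_{\F[U]}CF^-(Y)\longrightarrow CF^-(Y_1)
\]
with the following property. Let $N:\varnothing\to Y$ have a spin$^c$ structure $\fs_N$, and let $N^\circ:S^3\to Y$ be obtained by removing a ball. If the cycle $y$ represents $f_{N^\circ,\fs_N}(1)$, then every cycle $x\in CF^-(Y_0)$ satisfies
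\[
[g_{Q,\fs_Q}(x\ot y)]=\sum_\fs f_{Q\cup_YN,\fs}[x],
\]
where $\fs$ ranges over the spin$^c$ structures that restrict to $\fs_N$ and $\fs_Q$.
\end{enumerate}
\end{theorem}

In (\ref{item: three ends}), $g_{Q,\fs_Q}$ is the graph cobordism map of a fixed tripod joining the three basepoints. Equip $N$ with an arc from an interior point to the basepoint of $Y$. The composite graph is then a path with one trivial strand attached. The formula is the composition law for graph cobordisms, followed by the invariance of the maps under removal of a trivial strand.

\subsection{The truncated functor}
\begin{definition}\label{defn: F}
A connected cobordism $W:Y_0\to Y_1$ between homology spheres is \emph{admissible} if $H_1(W)=H_2(W)=0$. Equivalently, it is an $\F$-homology cobordism. For a homology sphere $Y$, set
\[
F(Y)=HF^-_{\geq-1}(Y)[1],
\]
where $HF^-$ is graded by the Maslov degree modulo $2$. Set $F(W)=\sum_\fs f_{W,\fs}$ if $W$ is admissible, and $F(W)=0$ otherwise.
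\end{definition}

An admissible cobordism has $\chi=\sigma=0$, and all its spin$^c$ structures are torsion. Thus the sum is finite and preserves the Maslov degree, so it does restrict to the truncation. Also $\iota(W)=0$.

\begin{lemma}\label{lem: MV}
Suppose that $W$ is the union of two connected manifolds $P$ and $Q$ along a closed connected $3$-manifold $Y$. Then $H_1(W)=H_2(W)=0$ if and only if
\[
H_i(Y)\longrightarrow H_i(P)\op H_i(Q)
\]
is bijective for $i=1$ and surjective for $i=2$.
\end{lemma}
\begin{proof}
Apply the Mayer--Vietoris sequence, using $\widetilde H_0(Y)=0$.
\end{proof}

In particular, a composite of two connected cobordisms between homology spheres is admissible exactly when both factors are. Together with Theorem \ref{thm: HF}(\ref{item: composition}), this shows that $F$ is a functor on homology spheres and all connected cobordisms.

\begin{proposition}\label{prop: Euler}
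For a homology sphere $Y$, there is a graded isomorphism
\[
F(Y)\op F(-Y)^*[1]\cong HF^-_{\geq-1}(Y)[1]\op HF^+_{\leq-1}(Y).
\]
This space is isomorphic to $HF^+_\red(Y)\op\F^{|d(Y)|/2}$ and has Euler characteristic $\lambda(Y)$.
\end{proposition}
\begin{proof}
We use the following facts from \cite{OS03,OS06}. The group $HF^-(Y)$ is the sum of a tower in degrees $d-2,d-4,\dots$ and $HF^-_\red(Y)$, where $d=d(Y)$ is even. The group $HF^+(Y)$ is the sum of a tower in degrees $d,d+2,\dots$ and $HF^+_\red(Y)$. Moreover,
\[
HF^-_{\red,j}(Y)\cong HF^+_{\red,j+1}(Y),\qquad HF^-_j(-Y)^*\cong HF^+_{-j-2}(Y),
\]
and, by \cite[Theorem 1.3]{OS03},
\begin{equation}\label{eq: OS Casson}
\lambda(Y)=\chi(HF^+_\red(Y))-d/2.
\end{equation}
The last formula says that $\chi(HF^+_{\leq2n-1}(Y))=n+\lambda(Y)$ for large $n$. By universal coefficients, it therefore holds over $\F$ as well.

The duality gives $F(-Y)^*[1]\cong HF^+_{\leq-1}(Y)$. This space consists of $HF^+_{\red,\leq-1}(Y)$ and $\max(0,-d/2)$ even generators. The space $F(Y)$ consists of $HF^+_{\red,\geq0}(Y)$, with its usual parity, and $\max(0,d/2)$ odd generators. Now apply \eqref{eq: OS Casson}.
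\end{proof}

\section{A tree algebra from Floer homology}\label{sec: algebra}
In this section, we extend $F$ to a tree algebra. The letters $Y_0$ and $Y_1$ denote homology spheres, except in lists of inputs, and all cobordisms are connected.

\subsection{The state spaces}
\begin{construction}\label{cons: spaces}
Let $Y$ be a closed connected $3$-manifold.

Let $\widetilde A_0(Y)$ be the vector space with one basis element, of degree $\iota(N)$, for each cobordism $N:\varnothing\to Y$. A finite sum $\sum_iN_i$ is \emph{null} if
\[
\sum_iF(Q\cup_YN_i)=0\quad\text{for all }Y_0,Y_1\text{ and all }Q:Y_0\sqcup Y\to Y_1.
\]

Let $\widetilde A_1(Y)$ be the direct sum of the spaces $F(Y_0)$ over all $Y_0$ and all cobordisms $P:Y_0\to Y$. Write $(P,x)$ for the element $x$ of the summand indexed by $P$, and give it degree $|x|+\iota(P)$. A finite sum $\sum_i(P_i,x_i)$ is \emph{null} if
\[
\sum_iF(Q\circ P_i)x_i=0\quad\text{for all }Y_1\text{ and all }Q:Y\to Y_1.
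\]

For $j=0,1$, let $A_j(Y)$ be the quotient of $\widetilde A_j(Y)$ by the null elements.
\end{construction}

The map $F(W)$ is even, and it vanishes unless $\iota(W)=0$. Since $\iota$ is additive, the homogeneous parts of a null element are null. Thus $A_0(Y)$ and $A_1(Y)$ are graded.

\begin{proposition}\label{prop: finite rank}
The spaces $A_0(Y)$ and $A_1(Y)$ are finite-dimensional.
\end{proposition}
\begin{proof}
Let $P$ be a cobordism to $Y$ from the empty set or from a homology sphere. Call $P$ \emph{good} if $H_i(Y)\to H_i(P)$ is surjective for $i=1,2$. In that case, define the \emph{type} of $P$ to be the pair of kernels of these two maps. Since $\F$ is finite, the set $T$ of types is finite. Lemma \ref{lem: MV} has two consequences.
\begin{itemize}
\item If $P$ is not good, then no cobordism obtained by gluing some $Q$ to $P$ along $Y$ is admissible.
\item If $P$ is good, then the admissibility of such a cobordism depends only on $Q$ and the type of $P$.
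\end{itemize}
Write $\epsilon(Q,t)=1$ if $Q$ gives an admissible cobordism with the good manifolds of type $t$, and $\epsilon(Q,t)=0$ otherwise.

For a good $P$, the numbers $b_1(P)$ and $b_2(P)$ are at most $\dim H_1(Y)$. Duality gives $b_3(P)\leq b_1(P)+1$. Thus $\chi(P)$ and $\sigma(P)$ are bounded in terms of $Y$. By Theorem \ref{thm: HF}(\ref{item: maps}), there is a constant $c$, depending only on $Y$, such that the elements
\[
v(N)=\sum_{\fs\ \mathrm{torsion}}f_{N^\circ,\fs}(1),\qquad v(P,x)=\sum_{\fs\ \mathrm{torsion}}f_{P,\fs}(x)
\]
lie in $HF^-_{\tor,\geq c}(Y)$ for all good $N$ and $P$ and all $x\in F(Y_0)$. Define linear maps
\[
\Psi_j:\widetilde A_j(Y)\longrightarrow\bigoplus_{t\in T}HF^-_{\tor,\geq c}(Y)
\]
as follows. A generator with good underlying manifold of type $t$ is sent to its class $v$ in the summand $t$. All other generators are sent to zero. The target is finite-dimensional by \eqref{eq: finite}, so it suffices to show that $\ker\Psi_j$ consists of null elements.

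Consider first $j=1$. Let $P$ be good of type $t$, and let $Q:Y\to Y_1$. If $Q\circ P$ is admissible, then each of its spin$^c$ structures restricts to torsion structures on $P$ and $Q$. Summing Theorem \ref{thm: HF}(\ref{item: composition}) over torsion structures, we obtain
\[
F(Q\circ P)x=\epsilon(Q,t)\sum_{\fs_Q\ \mathrm{torsion}}f_{Q,\fs_Q}\bigl(v(P,x)\bigr).
\]
If $Q\circ P$ is not admissible, both sides vanish. For fixed $Q$, the right side is a linear function of $\Psi_1(P,x)$. Hence every element of $\ker\Psi_1$ is null.

For $j=0$, let $Q:Y_0\sqcup Y\to Y_1$, and let $N$ be good of type $t$. In the same way, Theorem \ref{thm: HF}(\ref{item: three ends}) gives
\[
F(Q\cup_YN)[x]=\epsilon(Q,t)\sum_{\fs_Q\ \mathrm{torsion}}[g_{Q,\fs_Q}(x\ot y)],
\]
where $y$ is a cycle representing $v(N)$. Since $x$ is a cycle and $g_{Q,\fs_Q}$ is a chain map, the right side depends only on the homology class of $y$, and it does so linearly. Hence every element of $\ker\Psi_0$ is null.
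\end{proof}

\begin{lemma}\label{lem: on spheres}
If $Y$ is a homology sphere, then $(P,x)\mapsto F(P)x$ induces a graded isomorphism $A_1(Y)\cong F(Y)$.
\end{lemma}
\begin{proof}
Taking $Q$ to be the cylinder shows that null elements map to zero. Conversely, an element that maps to zero is null, because $F(Q\circ P)=F(Q)F(P)$. Taking $P$ to be the cylinder gives surjectivity. The map is even since $F(P)=0$ unless $\iota(P)=0$.
\end{proof}

\subsection{The operations}
We have no control over $\chi(A_0(Y))$. We therefore double this space by an odd variable that acts trivially on $A_1(Y)$.

\begin{construction}\label{cons: operations}
Let $\Lambda=\F[\eta]/(\eta^2)$ with $\eta$ odd, and let $\pi:\Lambda\to\F$ send $\eta$ to $0$. Set
\[
A(Y)=\bigl(A_0(Y)\ot\Lambda\bigr)\op A_1(Y).
\]
For $W:Y_1\sqcup\cdots\sqcup Y_n\to Y$ with arbitrary connected inputs, define $A(W)$ on generators as follows.
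\begin{itemize}
\item If the inputs are $N_i\ot l_i$ for all $i$, then the output is
\[
\bigl(W\circ(N_1\sqcup\cdots\sqcup N_n)\bigr)\ot l_1\cdots l_n.
\]
For $n=0$, this is $W\ot1$.
\item If the $j$-th input is $(P,x)$ and the others are $N_i\ot l_i$, then the output is
\[
\Bigl(\prod_{i\neq j}\pi(l_i)\Bigr)\bigl(W\circ(N_1\sqcup\cdots\sqcup P\sqcup\cdots\sqcup N_n),x\bigr).
\]
\item If at least two inputs lie in $A_1$, then the output is zero.
\end{itemize}
\end{construction}

\begin{proposition}\label{prop: tree algebra}
Construction \ref{cons: operations} defines a tree algebra. For a homology sphere $Y$, we have $A(Y)=(A_0(Y)\ot\Lambda)\op F(Y)$, and the first summand has Euler characteristic zero. A cobordism $W$ between homology spheres preserves the two summands and acts on the second by $F(W)$.
\end{proposition}
\begin{proof}
We first check that the operations descend to the quotients. Put a null element in the $i$-th input and generators in the other inputs. Let $Q$ be any cobordism used to test the output in Construction \ref{cons: spaces}. The union of $Q$, $W$, and the manifolds in the other inputs is connected. It has one of the following forms.
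\begin{itemize}
\item If the $i$-th input lies in $\widetilde A_0$, it is a cobordism from the union of a homology sphere and $Y_i$ to a homology sphere. The incoming homology sphere belongs to $Q$, or to the unique input in $\widetilde A_1$.
\item If the $i$-th input lies in $\widetilde A_1$, it is a cobordism from $Y_i$ to a homology sphere.
\end{itemize}
In either case it is a test for the $i$-th input. So the output is null.

The spaces are finite-dimensional by Proposition \ref{prop: finite rank}, and $A(W)$ has degree $\iota(W)$ by additivity. The first two axioms follow from the associativity of gluing, since $\Lambda$ is commutative and $\pi$ is a ring homomorphism. When two inputs of a composite lie in $A_1$, both sides of the second axiom vanish.

Suppose that $W$ contains a nonseparating hypersurface as in Definition \ref{defn: tree algebra}(\ref{item: loops}). It remains nonseparating after inputs and a test are glued to $W$. The resulting cobordism has $H_1\neq0$, so it is not admissible. Thus every output of $W$ is null.

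The remaining statements follow from $\chi(\Lambda)=0$ and Lemma \ref{lem: on spheres}.
\end{proof}

\section{Construction of the TQFT functor}\label{sec: functor}
In this section, we turn any tree algebra into a TQFT and deduce the existence statements.

\subsection{From tree algebras to TQFTs}
Let $C=\F[x]/(x^2)$, placed in even degree. Define $\tau:C\to\F$ by $\tau(1)=0$ and $\tau(x)=1$. The pairing $\tau(cc')$ is perfect, with copairing $1\ot x+x\ot1$. Therefore
\begin{equation}\label{eq: Frobenius}
\tau(c)\tau(xc')+\tau(cx)\tau(c')=\tau(cc'),\qquad \tau(c\cdot1\cdot x)+\tau(c\cdot x\cdot1)=0
\end{equation}
for all $c,c'\in C$. For a cobordism $W:Y\to Y'$, write $W^\vee:-Y'\to-Y$ for the same oriented manifold with the roles of its ends exchanged.

\begin{theorem}\label{thm: extension}
For every tree algebra $A$, there is a graded oriented TQFT $Z$ with
\[
Z(Y)=\bigl(A(Y)\op A(-Y)^*[\beta(Y)]\bigr)\ot C
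\]
for connected $Y$. A connected cobordism $W$ between connected manifolds acts by
\[
Z(W)=\bigl(A(W)\op A(W^\vee)^*\bigr)\ot\id_C.
\]
\end{theorem}
\begin{proof}
Put $V(Y)=A(Y)\op A(-Y)^*[\beta(Y)]$, and write its elements as $(a,\alpha)$. For disconnected $Y$, let $Z(Y)$ be the tensor product over the components. We first assign a multilinear form to each manifold whose whole boundary is regarded as incoming.

\textbf{The forms.}
Let $W:Y_1\sqcup\cdots\sqcup Y_n\to\varnothing$ be connected, with connected $Y_i$. Let $W_i$ be the same manifold, regarded as a cobordism from the other components to $-Y_i$. For $v_i=(a_i,\alpha_i)\in V(Y_i)$ and $c_i\in C$, set
\begin{equation}\label{eq: forms}
\begin{aligned}
\langle W\rangle_V(v_1,\dots,v_n)&=\sum_{i=1}^n\alpha_i\bigl(A(W_i)(a_1,\dots,\widehat{a_i},\dots,a_n)\bigr),\\
\langle W\rangle_C(c_1,\dots,c_n)&=\tau(c_1\cdots c_n).
\end{aligned}
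\end{equation}
Let $\langle W\rangle=\langle W\rangle_V\ot\langle W\rangle_C$. For $n=0$, this is zero. For disconnected $W$, take the product over the components. These forms are invariant under diffeomorphisms and compatible with reordering. Since $\iota(W_i)=\iota(W)+\beta(Y_i)$, the shift in the definition of $V$ makes $\langle W\rangle$ homogeneous of degree $\iota(W)$.

For the cylinder $Y\sqcup(-Y)\to\varnothing$, the first form in \eqref{eq: forms} is $\alpha_1(a_2)+\alpha_2(a_1)$. This is a perfect pairing. Choose bases $(e_r)$ of $A(Y)$ and $(e'_s)$ of $A(-Y)$, with dual bases $(e^r)$ and $(e'^s)$. The copairing is
\begin{equation}\label{eq: copairing}
\sum_r(e_r,0)\ot(0,e^r)+\sum_s(0,e'^s)\ot(e'_s,0)\in V(Y)\ot V(-Y).
\end{equation}
Its tensor product with $1\ot x+x\ot1$ is the copairing for $Z$, and it has degree $\beta(Y)$.

We claim that gluing two boundary components $Y$ and $-Y$ of any manifold corresponds to inserting this copairing in its form. The form and the copairing are both tensor products of a $V$-part and a $C$-part, so the two contractions can be computed separately. There are two cases.

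\textbf{Gluing two different components.}
Suppose that $Y$ is an input of $W$ and $-Y$ is an input of $W'$, where $W$ and $W'$ are distinct connected components. The claim for the $C$-part is the first identity in \eqref{eq: Frobenius}.

For the $V$-part, consider the first sum in \eqref{eq: copairing}. When $(0,e^r)$ is inserted in $\langle W'\rangle_V$, only the term having this component as its output survives. It equals $e^r(A(W')(a'))$, where $W'$ is regarded as a cobordism to $Y$ and $a'$ is the list of $A$-parts of its other inputs. When $(e_r,0)$ is inserted in $\langle W\rangle_V$, the surviving terms are indexed by the other inputs of $W$. Summing over $r$ gives
\[
\sum_i\alpha_i\bigl(A(W_i)(\dots,A(W')(a'),\dots)\bigr),
\]
where $i$ ranges over those inputs. By the composition axiom, these are exactly the terms of $\langle W\cup_YW'\rangle_V$ whose output lies in $W$. In the same way, the second sum in \eqref{eq: copairing} gives the terms whose output lies in $W'$. This proves the claim in the first case.

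\textbf{Gluing a component to itself.}
Suppose that $Y$ and $-Y$ are inputs of the same connected $W$. The contraction vanishes, by the second identity in \eqref{eq: Frobenius}. On the other hand, the glued manifold contains $Y$ as a nonseparating hypersurface. Its form vanishes by Definition \ref{defn: tree algebra}(\ref{item: loops}) if it has boundary, and by definition if it is closed. This proves the claim.

\textbf{The functor.}
For an arbitrary cobordism $W:Y\to Y'$, regard $W$ as a cobordism $Y\sqcup(-Y')\to\varnothing$. Contract its form with the copairings for the components of $Y'$ to obtain $Z(W):Z(Y)\to Z(Y')$. Cylinders give the identity, by the definition of the copairing. Applying the claim to one component of the middle manifold at a time gives the composition law. The functor is symmetric monoidal by construction. The degree of $Z(W)$ is the degree of the form plus $\beta(Y')$, which is $\iota(W)$. The last formula in the statement is \eqref{eq: forms} for $n=2$.
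\end{proof}

\subsection{The theory in characteristic two}\label{subsec: proof of existence}
\begin{proof}[Proof of Theorem \ref{thm: oriented}]
Apply Theorem \ref{thm: extension} to the tree algebra of Proposition \ref{prop: tree algebra}. For a homology sphere $Y$, the number $\beta(Y)$ is odd. Hence
\[
Z(Y)=\bigl(F(Y)\op F(-Y)^*[1]\bigr)\ot C\op E(Y),
\]
where
\[
E(Y)=\Bigl((A_0(Y)\ot\Lambda)\op(A_0(-Y)\ot\Lambda)^*[1]\Bigr)\ot C.
\]
We have $\chi(E(Y))=0$ and $\chi(C)=2$. Proposition \ref{prop: Euler} now gives the second assertion. The third follows from the formula for $Z(W)$ in Theorem \ref{thm: extension} and the last statement of Proposition \ref{prop: tree algebra}.
\end{proof}

By Proposition \ref{prop: regrade}, we obtain a TQFT $Z^J$ over $\F$ with $\chi(Z^J(Y,J))=\pm2\lambda(Y)$ for every homology sphere. Extending scalars proves the existence statement of Theorem \ref{thm: main} for every field of characteristic two.

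\section{The obstruction in other characteristics}\label{sec: obstruction}
In this section, we prove the nonexistence statements of Theorem \ref{thm: main}.

Fix a Heegaard splitting $S^3=H\cup_\Sigma H'$ of genus $4$. Let $\cM$ be the mapping class group of $\Sigma$ relative to a disk, and let $\cI\subset\cM$ be the Torelli group. For $\varphi\in\cM$, let $Y_\varphi$ be obtained by inserting the mapping cylinder of $\varphi$ between $H$ and $H'$. It is a homology sphere when $\varphi\in\cI$. The following lemma is proved in Appendix \S\ref{sec: appendix}.

\begin{lemma}\label{lem: Casson mod p}
For every finite index subgroup $\cM'\subset\cM$ and every prime $p$, there is $\varphi\in\cM'\cap\cI$ with $\lambda(Y_\varphi)\equiv\pm1\pmod p$.
\end{lemma}

\begin{theorem}\label{thm: obstruction}
Let $Z:\Cob^\theta\to\sVect_\K$ be a TQFT, and let $a,b\in\Z$ with $a\neq0$ in $\K$. Then there is a homology sphere $Y$ with a $\theta$-structure $\xi$ such that
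\[
\chi(Z(Y,\xi))\notin\{b+a\lambda(Y),\ b-a\lambda(Y)\}.
\]
\end{theorem}
\begin{proof}
A point of $B$ gives a $\theta$-structure to every framed $4$-manifold. Thus $M\mapsto Z(S^1\times M)$, with the product framing, defines a functor $Z'$ on framed $3$-dimensional cobordisms. For a closed framed $Y$, let $\xi$ be the induced structure on $\R\op TY$. Then $S^1\times Y$ is the trace of the identity of $(Y,\xi)$, so
\begin{equation}\label{eq: trace}
Z'(Y)=\chi(Z(Y,\xi))\cdot1\in\K.
\end{equation}

Choose a framing of $S^3$. It restricts to a framing $t$ of $\R\op T\Sigma$. The homotopy classes of oriented framings of this bundle form a torsor over
\[
[\Sigma,SO(3)]\cong H^1(\Sigma;\Z/2),
\]
which is finite. So the stabilizer $\cM_t$ of the class of $t$ has finite index in $\cM$, and it is finitely generated.

For each element of a finite generating set of $\cM_t$, choose a framing of its mapping cylinder that agrees with $t$ on both ends. These framed cobordisms are invertible, since a homotopy of framings can be reversed. We obtain a finitely generated free group $\Pi$, a surjection $w\mapsto\varphi_w$ onto $\cM_t$, and a representation $\rho$ of $\Pi$ on $Z'(\Sigma,t)$. The handlebodies give a vector $v$ and a covector $u$. By \eqref{eq: trace},
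\begin{equation}\label{eq: coefficient}
u(\rho(w)v)=\chi(Z(Y_{\varphi_w},\xi_w))\cdot1
\end{equation}
for a structure $\xi_w$ determined by $w$.

Choose a basis of $Z'(\Sigma,t)$. Let $R\subset\K$ be the subring generated by $a^{-1}$, the entries of $u$ and $v$, and the entries of the images under $\rho$ of the generators and their inverses. This ring is finitely generated, so its quotient by a maximal ideal $\mathfrak m$ is a finite field. The characteristic $p$ of this field does not divide $a$. Let $\Pi'$ be the kernel of $\rho$ modulo $\mathfrak m$. It has finite index in $\Pi$, so its image $\cM'$ has finite index in $\cM$.

By Lemma \ref{lem: Casson mod p}, there is $w\in\Pi'$ such that $\varphi_w\in\cI$ and $\lambda(Y_{\varphi_w})\equiv\pm1\pmod p$. Reducing \eqref{eq: coefficient} modulo $\mathfrak m$, for $w$ and for the empty word, gives
\[
\chi(Z(Y_{\varphi_w},\xi_w))\equiv\chi(Z(S^3,\xi_1))\pmod p.
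\]
If the theorem were false, then the right side would equal $b$, and the left side would be congruent to $b\pm a$. This contradicts $p\nmid a$.
\end{proof}

Taking $b=0$ completes the proof of Theorem \ref{thm: main}.

\appendix
\section{Proof of the lemma on the Casson invariant}\label{sec: appendix}
In this appendix, we prove Lemma \ref{lem: Casson mod p}. Let $\pi$ be the fundamental group of the complement of the disk in $\Sigma$, and let $I\subset\Z[\pi]$ be the augmentation ideal. The group $\cM$ acts on the finitely generated free abelian group
\[
L=\Z[\pi]/I^4,
\]
and $\cI$ acts unipotently. By Magnus's theorem, the kernel $\cJ$ of this action consists of the classes that act trivially on $\pi/\Gamma_4\pi$, where $\Gamma_1\pi=\pi$ and $\Gamma_{j+1}\pi=[\pi,\Gamma_j\pi]$. Thus $\cJ$ is the kernel of the second Johnson homomorphism.

Let $S=\Sp(8,\Z)$, and let $\widetilde S$ be its universal central extension. The kernel of $\widetilde S\to S$ is infinite cyclic, with a generator $z$. We use four known results.

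\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{item: Deligne} Every finite index subgroup of $\widetilde S$ contains $z^2$ \cite{Del78}; see also \cite[\S3.2]{FP}.
\item\label{item: Meyer} Meyer's signature cocycle $\mu:S\times S\to\Z$ is normalized, and its class is four times a generator of $H^2(S;\Z)\cong\Z$ \cite{Mey73}. Since $\widetilde S$ is classified by a generator, there is a function $\nu:\widetilde S\to\Z$ with
\[
\nu(xy)=\nu(x)+\nu(y)+\mu(x,y),\qquad \nu(z)=\pm4.
\]
\item\label{item: Morita} There are a crossed homomorphism $k:\cM\to H_1(\Sigma;\Z)$, a function $\delta:\cM\to\Z$, and signs $\epsilon_1,\epsilon_2$ such that
\[
\delta(\varphi\psi)=\delta(\varphi)+\delta(\psi)+\epsilon_1\,k(\varphi^{-1})\cdot k(\psi)+3\epsilon_2\,\mu(\varphi,\psi)
\]
for all $\varphi,\psi\in\cM$, and $\delta(\varphi)=\pm24\lambda(Y_\varphi)$ for $\varphi\in\cJ$. The function $\delta$ is Morita's core of the Casson invariant \cite[\S\S5--6]{Mor89}; see also \cite{MM13} and \cite[(1.1)]{Fae21}. The signs depend on conventions and play no role below.
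\item\label{item: CSP} Let $G\subset GL(L)$ be solvable. Every finite index subgroup of $G$ contains all elements of $G$ that act trivially on $L/nL$, for some $n\geq1$ \cite[Chapter 4]{Seg83}.
\end{enumerate}

Let $\widetilde\cM=\cM\times_S\widetilde S$. Both of its projections are surjective.

\begin{lemma}\label{lem: closure}
Every finite index subgroup $\Delta\subset\widetilde\cM$ contains an element $(\varphi,z^2)$ with $\varphi\in\cJ$.
\end{lemma}
\begin{proof}
The subgroup $\Delta_0=\{\psi\in\cI\mid(\psi,1)\in\Delta\}$ has finite index in $\cI$. Apply \ref{item: CSP} to the unipotent group $\cI/\cJ$. We obtain $n$ such that every element of $\cI$ acting trivially on $L/nL$ lies in $\Delta_0\cJ$.

Let $\Delta'\subset\Delta$ consist of the elements whose first coordinate acts trivially on $L/nL$. It has finite index in $\widetilde\cM$, so its image has finite index in $\widetilde S$. By \ref{item: Deligne}, there is an element $(\psi,z^2)\in\Delta'$. Then $\psi\in\cI$, and hence $\psi=\psi_0\varphi$ with $\psi_0\in\Delta_0$ and $\varphi\in\cJ$. It follows that
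\[
(\varphi,z^2)=(\psi_0,1)^{-1}(\psi,z^2)\in\Delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: Casson mod p}]
Put $m=24p$. The elements $\varphi\in\cM'$ with $k(\varphi)\equiv0\pmod m$ form a finite index subgroup. Indeed, they are the stabilizer of the origin for the affine action on $H_1(\Sigma;\Z/m)$ defined by $k$. By \ref{item: Meyer} and \ref{item: Morita}, the formula
\[
(\varphi,x)\longmapsto\delta(\varphi)-3\epsilon_2\,\nu(x)\pmod m
\]
defines a homomorphism on the preimage of this subgroup in $\widetilde\cM$. Its kernel $\Delta$ has finite index in $\widetilde\cM$.

By Lemma \ref{lem: closure}, there is $\varphi\in\cJ$ with $(\varphi,z^2)\in\Delta$. In particular, $\varphi\in\cM'\cap\cI$. Since $\nu(z^2)=\pm8$, we have $\delta(\varphi)\equiv\pm24\pmod{24p}$. By \ref{item: Morita}, this gives $\lambda(Y_\varphi)\equiv\pm1\pmod p$.
\end{proof}

\end{document}
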